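\documentclass[titlepage,11pt]{article}
\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\newcommand\blackslug{\hbox{\hskip 1pt \vrule width 4pt height 8pt depth 1.5pt
        \hskip 1pt}}
\newcommand\bbox{\hfill \quad \blackslug \bigbreak}
\def\LL{,\ldots,}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\step}[2]{\medskip\noindent(#1) {\em #2}\par\medskip\noindent}

\title{Near-polynomial bounds for path-induced trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
A copy of a rooted tree in a graph is ``path-induced'' if each of its paths starting at the root is induced.
Nguyen, Scott and Seymour proved that graphs with no path-induced copy of a fixed rooted tree and no clique of size $t$
have bounded chromatic number. Their bound is exponential in $t$, and they asked whether it can be made polynomial.
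We prove a bound of $2^{(\log t)^{1+o(1)}}$ for every rooted tree. This is new even for long paths, where the best
previous bound was $t^{O(\log t)}$. We also show that, up to a polynomial, the optimal bound depends only on the height
of the tree. With a recent theorem of Huang and Zhou, this gives a polynomial bound for all rooted trees of height at most six.
\end{abstract}

\section{Introduction}

Graphs are finite and simple, $\chi(G)$ and $\omega(G)$ are the chromatic and clique numbers of $G$, and logarithms are to base two.
Gy\'arf\'as~\cite{gyarfastree} and Sumner~\cite{sumner} proposed the following, which is still open:
\begin{thm}\label{GS}
{\bf Conjecture: }If $T$ is a tree, then among graphs $G$ with no induced copy of $T$, $\chi(G)$ is bounded by a function of $\omega(G)$.
\end{thm}

A {\em rooted tree} $(T,r)$ consists of a tree $T$ and one of its vertices $r$. Its {\em height} is the largest length (number of edges)
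of a path of $T$ starting at $r$. A copy of $T$ as a subgraph of $G$ is a {\em path-induced copy} of $(T,r)$ if all its paths
starting at the image of $r$ are induced in $G$. Nguyen, Scott and Seymour~\cite{note} proved a weakening of \ref{GS}:
\begin{thm}\label{NSS}
If $(T,r)$ is a rooted tree, then among graphs $G$ with no path-induced copy of $(T,r)$, $\chi(G)$ is bounded by a function of $\omega(G)$.
\end{thm}

Their proof gives an exponential function, and they asked whether a polynomial suffices. When $T$ is the $n$-vertex path $P_n$,
rooted at an end, this is a question of Esperet, Lemoine, Maffray and Morel~\cite{elmm} about {\em $P_n$-free} graphs, those
with no induced $P_n$. For these, Gy\'arf\'as~\cite{gyarfasprob} gave an exponential bound. For $P_5$, Scott, Seymour and
Spirkl~\cite{poly4} gave a quasi-polynomial bound and Nguyen~\cite{p5} a polynomial one. Very recently Huang and Zhou~\cite{p7}
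proved a polynomial bound for $P_7$. For longer paths, the best result is due to Zhou, Huang and Zhou~\cite{quasi}:
\begin{thm}\label{ZHZ}
For every $n\ge 3$ there exists $c$ such that $\chi(G)\le \omega(G)^{c\log\omega(G)}$ for every non-null $P_n$-free graph $G$.
\end{thm}

We improve both \ref{NSS} and \ref{ZHZ}:
\begin{thm}\label{mainthm}
For every rooted tree $(T,r)$ there exists $c$ such that for all $t\ge 4$, every graph $G$ with no path-induced copy of $(T,r)$
and no clique of size $t$ satisfies
$$\chi(G)\le t^{2^{c\sqrt{\log\log t}}}=2^{(\log t)^{1+o(1)}}.$$
\end{thm}

We do not obtain a polynomial bound in general, but we show that the question for trees is equivalent to the question for paths.
Let $g_s(w)$ be the largest chromatic number of a $P_{s+1}$-free graph with clique number at most $w$.
\begin{thm}\label{reduction}
For every rooted tree $(T,r)$ of height $s\ge 1$ there exists $c$ such that for all $w\ge1$, every graph $G$ with no path-induced
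copy of $(T,r)$ and with $\omega(G)\le w$ satisfies $\chi(G)\le (2w\,g_s(w))^c$.
\end{thm}

A $P_{s+1}$-free graph has no path-induced copy of a tree of height $s$, and $g_s(w)\ge w$ when $s\ge2$. So for $s\ge 2$ this is best
possible up to the value of $c$. The theorem of~\cite{p7} says that $g_6(w)$ is at most a fixed power of $w$, and hence:
\begin{thm}\label{six}
For every rooted tree $(T,r)$ of height at most six there exists $c$ such that $\chi(G)\le\omega(G)^c$ for every graph $G$
with no path-induced copy of $(T,r)$.
\end{thm}

The proofs of \ref{mainthm} and \ref{reduction} are self-contained, but several of the ideas have appeared before.
Our first lemma adapts the ``creature'' argument of~\cite{note}. Measuring non-neighbourhoods by their chromatic number
is as in~\cite{p5}. The main induction, on the length of an induced path entering a set, descends from the path argument
of~\cite{gyarfasprob}, and there is a similar induction in~\cite{quasi}. There it reduces the clique number by a constant
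factor at polynomial cost; here the factor can be chosen freely. This lets us feed the bound back into itself, as Nguyen, Scott and
Seymour~\cite{density5} did for the Erd\H{o}s-Hajnal problem.

Section 2 contains some lemmas, section 3 the proofs of \ref{mainthm} and \ref{reduction}, and section 4 some remarks on what is left open.

\section{Some lemmas}

For $X\subseteq V(G)$ we abbreviate $\chi(G[X])$ to $\chi(X)$. The set of neighbours of $x$ is $N(x)$, and $N[x]=N(x)\cup\{x\}$.
Fix integers $s,d\ge 1$, and let $K=(sd+2)^s$.

Let $x\in V(G)$ and $Y\subseteq V(G)$. Every vertex is {\em $0$-tall in $Y$}; and for $h\ge1$, $x$ is {\em $h$-tall in $Y$} if it has at
least $d$ neighbours in $Y$ that are $(h-1)$-tall in $Y\setminus N[x]$. Let $\mathcal G_h$ be the class of graphs $G$ in which no vertex is
$h$-tall in $V(G)$. It is closed under taking induced subgraphs. Let $f_h(w)$ be the largest chromatic number of a graph in
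$\mathcal G_h$ with clique number at most $w$. (This is finite, by \ref{local} below and induction on $w$.) Thus $f_0(w)=f_h(0)=0$.

If $d=1$ then $f_s=g_s$. If $(T,r)$ has height $s$ and at most $d$ vertices, then every graph with no path-induced copy of $(T,r)$
belongs to $\mathcal G_s$. Indeed, starting from an $s$-tall vertex we can embed $T$ greedily, parents before children, since each vertex has
$d$ possible images and fewer than $d$ have been used.

We need a variant of tallness, in which a path may stop early at a vertex whose remaining neighbours have large chromatic number.
Let $p$, $h\ge0$ and $m\ge1$ be integers. We say $x$ is {\em $(p,h,m)$-rich in $Y$} if
\begin{itemize}
\item $h=0$; or
\item $p\le 1$ and $\chi(N(x)\cap Y)\ge m$; or
\item $h\ge 1$ and $x$ has at least $d$ neighbours in $Y$ that are $(p-1,h-1,m)$-rich in $Y\setminus N[x]$.
\end{itemize}
The following facts are immediate by induction on $h$. Richness is preserved by enlarging $Y$ and by decreasing $p$, $h$ or $m$.
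All values $p\le1$ give the same notion. If $p>h$, then $(p,h,m)$-rich means the same as $h$-tall.

\begin{thm}\label{creature}
Let $R,Y\subseteq V(G)$, where no vertex in $R$ is $(1,h,m)$-rich in $Y$. Then there exists $X\subseteq Y$ with
$\chi(X)\le ((hd+2)^h-1)m$, such that every vertex in $R\cup X$ has at most $hd$ neighbours in $Y\setminus X$.
\end{thm}
\Proof
We use induction on $h$. If $h=0$ then $R=\emptyset$, and we take $X=\emptyset$. Let $h\ge1$, and $x\in R$. Let $R_x$ be the set of
neighbours of $x$ in $Y$ that are not $(1,h-1,m)$-rich in $Y\setminus N[x]$. Then $\chi(R_x)<m$, and $R_x$ contains all but at most
$d$ vertices of $N[x]\cap Y$. Let $X_x'$ be given by the inductive hypothesis for $R_x$ and $Y\setminus N[x]$, and let $X_x=R_x\cup X_x'$.
Then $\chi(X_x)\le (hd+2)^{h-1}m$, and every vertex in $\{x\}\cup X_x$ has at most $hd$ neighbours in $Y\setminus X_x$.

Let $X$ be the union of the sets $X_x\;(x\in R)$. Order these sets, and assign each vertex of $X$ to the first that contains it.
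Each vertex has at most $hd$ neighbours assigned to later sets, so the edges whose ends are assigned to different sets form
an $(hd+1)$-colourable graph. Hence $\chi(X)\le (hd+1)(hd+2)^{h-1}m\le((hd+2)^h-1)m$. This proves \ref{creature}.~\bbox

\begin{thm}\label{local}
If $G\in\mathcal G_s$, and $m\ge1$ is an integer with $\chi(N(x))<m$ for all $x\in V(G)$, then $\chi(G)\le 2Km$.
\end{thm}
\Proof
The second bullet in the definition of richness never applies, so no vertex is $(1,s,m)$-rich in $V(G)$. Apply \ref{creature} with $R=Y=V(G)$.
Since $G\setminus X$ has maximum degree at most $sd$, we have $\chi(G)\le (K-1)m+sd+1\le 2Km$. This proves \ref{local}.~\bbox

\begin{thm}\label{pendant}
Let $G\in\mathcal G_s$ with $\omega(G)\le w$, let $C\subseteq V(G)$, and let $B\ge 1$ be an integer. Let $F$ be the set of vertices
in $V(G)\setminus C$ with fewer than $B$ neighbours in $C$, and let $X$ be the set of vertices in $C$ with at least $d$ neighbours in $F$.
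Then $\chi(X)\le (2dB+1)f_{s-1}(w)$.
\end{thm}
\Proof
For each $x\in X$ choose a set $F_x\subseteq F$ of $d$ neighbours of $x$. Make a digraph on $X$, with an edge from $x$ to $y\ne x$ if
$y$ has a neighbour in $F_x$. Its outdegrees are at most $dB$, so $X$ can be partitioned into $2dB+1$ sets that are stable in this digraph.
Let $X'$ be one of them. If $x\in X'$ is $h$-tall in $Y\subseteq X'$, then $x$ is $(h+1)$-tall in
$Y\cup\bigcup_{y\in Y\cup\{x\}}F_y$. This follows by induction on $h$, since $N[x]\cap F_y=\emptyset$ for all $y\in X'\setminus\{x\}$.
Consequently $G[X']\in\mathcal G_{s-1}$. This proves \ref{pendant}.~\bbox

A vertex $x$ is {\em $\Lambda$-dense} to $Z\subseteq V(G)$ if $\chi(Z\setminus N(x))\le\chi(Z)/\Lambda$. The last lemma colours a graph
that looks roughly as if it were obtained from a smaller graph by substituting graphs of large chromatic number for its vertices.

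\begin{thm}\label{blocks}
Let $k,w,q,m,\mu,\Lambda$ be positive integers with $k\le w$, $\max(w,d)\le q\le m$, $m>f_s(\lfloor w/(k+1)\rfloor)$ and $\Lambda\ge 20sdq$.
Let $G\in\mathcal G_s$ with $\omega(G)\le w$. For $1\le i\le n$ let $Z_i,W_i\subseteq C_i\subseteq V(G)$, and let $D_i$ be the set of
vertices $\Lambda$-dense to $Z_i$. Suppose that for each $i$:
\begin{itemize}
\item $\chi(Z_i)\ge \Lambda m$, $\chi(C_i)\le\mu$, and $\chi(C_i\setminus W_i)\le m$;
\item $W_i\cap Z_j=\emptyset$ for all $j>i$; and
\item every vertex in $W_i$ has at most $q$ neighbours outside $C_i\cup D_i$.
\end{itemize}
Then $\chi(W_1\cup\cdots\cup W_n)\le 12Kk\,g_s(k)\mu$.
\end{thm}
\Proof
We may assume that $n\ge1$, and so $\mu>q$. Let $\eps_i=\chi(Z_i)/\Lambda$; thus $\eps_i\ge m\ge q$.
Say that $j$ {\em absorbs} $i$ if $\chi(Z_i\cap W_j)>(q+1)\eps_i$. This implies $j\ge i$, and every index absorbs itself.
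If $j$ does not absorb $i$, then $\chi(Z_i\cap C_j)\le(q+2)\eps_i$.
Two indices $i<j$ are {\em linked} if $W_i\cap D_j\ne\emptyset$.

\step{1}{If $j$ absorbs $i$, then $|D_i\setminus(C_j\cup D_j)|\le q$.}
Any $q+1$ vertices in $D_i$ have a common neighbour in $Z_i\cap W_j$, so one of them is in $C_j\cup D_j$, by the third bullet. This proves (1).

\step{2}{If $i<j$ are linked then $\chi(Z_j\setminus D_i)\le 3\eps_j$. Moreover, no $k+1$ indices are pairwise linked.}
Let $x\in W_i\cap D_j$. Apart from at most $q$ vertices, $Z_j\setminus D_i$ is contained in $(Z_j\setminus N(x))\cup(C_i\setminus W_i)$,
which gives the first assertion. Suppose that $k+1$ indices are pairwise linked. We build a clique by going through them in decreasing order.
At index $j$, delete from $Z_j$ the set $Z_j\setminus D_i$ for each smaller index $i$ in the list, and the set $Z_j\setminus N(x)$
for each vertex $x$ already in the clique. There are at most $w$ such $x$, and they all lie in $D_j$. So what remains has chromatic number at least
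$(\Lambda-3k-w)\eps_j\ge m$, and therefore includes a clique of size more than $w/(k+1)$, which we add.
We end with a clique of size more than $w$, a contradiction. This proves (2).

\medskip

Say that $j$ {\em swallows} $i$ if $i<j$, $j$ absorbs $i$, and $i,j$ are not linked. Go through $n,n-1\LL 1$ in turn, and select an index if it is
not swallowed by any index already selected. Let $\tau(i)=i$ if $i$ is selected, and otherwise let $\tau(i)$ be a selected index that swallows $i$.
From (1) and the third bullet:

\step{3}{Every vertex in $W_i$ has at most $2q$ neighbours outside $C_i\cup C_{\tau(i)}\cup D_{\tau(i)}$.}
Let $J$ be the graph on the selected indices in which linked indices are adjacent.

\step{4}{If $i,j\in V(J)$ are distinct and nonadjacent, then $\chi(Z_i\cap(C_j\cup D_j))\le(q+3)\eps_i$.}
Neither of $i,j$ swallows the other, and so neither absorbs the other. Since $\chi(Z_i\setminus W_i)\le\eps_i$, it suffices to show that
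$W_i\cap D_j=\emptyset$. If $i<j$ this holds by definition. Suppose that $j<i$ and $x\in W_i\cap D_j$. Apart from at most $q$ vertices, $Z_j$ is contained
in $(Z_j\setminus N(x))\cup C_i\cup D_i$. By the case already proved, $\chi(Z_j)\le(q+5)\eps_j<\Lambda\eps_j$, a contradiction. This proves (4).

\step{5}{$\chi(J)\le g_s(k)$.}
By (2), $\omega(J)\le k$, so it suffices to show that $J$ is $P_{s+1}$-free. Suppose that $P$ is an induced path of $J$ of length $s$.
For each $i\in V(P)$, in decreasing numerical order, we choose $F_i\subseteq Z_i\cap W_i$ with $|F_i|=d$, such that
$F_i\subseteq D_l$ for each neighbour $l<i$ of $i$ in $P$; and for each $j>i$ in $V(P)$, $F_i$ is complete to $F_j$ if $ij\in E(P)$, and has no edges to $F_j$ otherwise.
To see that this is possible, consider a previously chosen vertex $x\in F_j$. If $ij\in E(P)$ then $x\in D_i$, so $\chi(Z_i\setminus N(x))\le\eps_i$.
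If not, then $\chi(Z_i\cap N(x))\le(q+4)\eps_i$, by (4) and the third bullet. So, using (2), the vertices of $Z_i$ available for $F_i$ form a set
with chromatic number at least $(\Lambda-7-sd(q+4))\eps_i\ge d$. The sets $F_i$ are disjoint, by the second bullet.
But now if $i$ is an end of $P$, the vertices of $F_i$ are $s$-tall in $V(G)$, a contradiction. This proves (5).

\medskip

Give each $x\in W_1\cup\cdots\cup W_n$ an {\em index} $i$ with $x\in W_i$. Colour $J$ with $g_s(k)$ colours, and give each vertex of index $i$ the colour of $\tau(i)$.
Let $L$ be one of the resulting colour classes.

\step{6}{$\chi(N(x)\cap L)<6k\mu$ for every $x\in L$.}
Let $x$ have index $i$, let $j=\tau(i)$, and let $E_1=(N(x)\cap L\cap D_j)\setminus C_j$. By (3), $\chi((N(x)\cap L)\setminus E_1)\le 2(\mu+q)$.

Let $e\in E_1$ have index $l$. We claim that $l$ absorbs $j$. Since $e\notin C_j$, we have $l\ne j$; and since $e\in W_l\cap D_j$, $j$ does not swallow $l$.
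So $\tau(l)\ne j$. As $\tau(l)$ and $j$ have the same colour, they are nonadjacent in $J$. By (3) applied to $e$, and (4),
$$\Lambda\eps_j=\chi(Z_j)\le \eps_j+2q+\chi(Z_j\cap C_l)+(q+3)\eps_j.$$
Hence $\chi(Z_j\cap C_l)>(q+2)\eps_j$, and the claim follows.

For $a=1,2,\ldots$, while $E_a\neq\emptyset$, let $l_a$ be the largest index of a vertex in $E_a$, and let $E_{a+1}=(E_a\cap D_{l_a})\setminus C_{l_a}$.
Since $E_a\subseteq D_j$ and $l_a$ absorbs $j$, (1) gives $\chi(E_a\setminus E_{a+1})\le\mu+q$. The indices $l_1,l_2,\ldots$ are strictly decreasing and pairwise linked,
so by (2) there are at most $k$ of them. Thus $\chi(N(x)\cap L)\le(k+2)(\mu+q)<6k\mu$. This proves (6).

\medskip

By (6) and \ref{local}, each of the $g_s(k)$ classes has chromatic number at most $12Kk\mu$. This proves \ref{blocks}.~\bbox

\section{The proof}

Both theorems will follow from one recurrence:
\begin{thm}\label{recurrence}
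There exists $c$, depending only on $s$ and $d$, such that for all integers $1\le k\le w$,
$$f_s(w)\le (2w\,g_s(k))^c\,\bigl(1+f_s(\lfloor w/(k+1)\rfloor)+f_{s-1}(w)\bigr).$$
\end{thm}

Until this is proved, we fix $1\le k\le w$, and $G\in\mathcal G_s$ with $\omega(G)\le w$. Define
$$\sigma=(s+1)d,\quad B=s^2\sigma,\quad q_0=B+2sd,\quad q=wq_0+d,\quad \Lambda=100Ksdqw\,g_s(k),$$
$$m_0=\max\bigl\{q,\ (2dB+1)f_{s-1}(w),\ f_s(\lfloor w/(k+1)\rfloor)+1\bigr\}.$$
For $2\le p\le s+1$ let $B_p=(s+1-p)s\sigma$; thus $B_p+\sigma\le B$. ``Dense'' will mean $\Lambda$-dense.

For $2\le p\le s+1$ and an integer $m\ge m_0$, a pair $(A,Z)$ with $Z\subseteq A\subseteq V(G)$ is {\em $(p,m)$-good} if
\begin{itemize}
\item $\chi(Z)\ge\Lambda m$; and
\item for every $S\subseteq V(G)$ with $|S|\le B_p$, every vertex of $G$ that is not dense to $Z$ and has at least $pd$ neighbours in $A\setminus S$
is $(p,s,m)$-rich in $A\setminus S$.
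\end{itemize}
A set $Y$ {\em includes} the pair if $A\subseteq Y$. We will show by induction on $p$ that sets of large chromatic number include good pairs.
When $p=s+1$ this will contradict $G\in\mathcal G_s$.

\begin{thm}\label{base}
For $m\ge m_0$, every $Y\subseteq V(G)$ with $\chi(Y)\ge\Lambda^{B+2d+2}m$ includes a $(2,m)$-good pair.
\end{thm}
\Proof
Since $\Lambda>2K$, applying \ref{local} $B+2d$ times gives a clique $Q\subseteq Y$ of size $B+2d$, and a set $Z\subseteq Y\setminus Q$ complete to $Q$, with $\chi(Z)\ge\Lambda^2m$.
Let $A=Q\cup Z$. Let $|S|\le B_2$, and let $x$ be a vertex that is not dense to $Z$ and has at least $2d$ neighbours in $A\setminus S$.
Write $A'=A\setminus(S\cup N[x])$ and $Z'=Z\cap A'$. Then $\chi(Z')\ge\Lambda m-B-1\ge 2m$.
We need $d$ neighbours of $x$ in $A\setminus S$ that are $(1,s-1,m)$-rich in $A'$. We may assume that $s\ge2$.

Every vertex in $Q$ is $(1,s-1,m)$-rich in $A'$, being complete to $Z'$. So we may assume that $x$ has fewer than $d$ neighbours in $Q\setminus S$.
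Then $|Q\cap A'|\ge d$, and $x$ has at least $d$ neighbours in $Z\setminus S$. Let $u$ be one of these. Either $\chi(N(u)\cap Z')\ge m$, or
$\chi(Z'\setminus N[u])\ge m$; and in the second case every vertex of $Q\cap A'$ is a neighbour of $u$ that is $(0,s-2,m)$-rich in $A'\setminus N[u]$.
In both cases $u$ is $(1,s-1,m)$-rich in $A'$. This proves \ref{base}.~\bbox

\begin{thm}\label{induction}
Let $2\le p\le s$ and $a\ge1$ be integers. Suppose that for all $m\ge m_0$, every subset of $V(G)$ with chromatic number at least $\Lambda^am$ includes a $(p,m)$-good pair.
Then for all $m\ge m_0$, every $Y\subseteq V(G)$ with $\chi(Y)\ge\Lambda^{2a+1}m$ includes a $(p+1,m)$-good pair.
\end{thm}
\Proof
Suppose that $Y$ includes no $(p+1,m)$-good pair; we will bound $\chi(Y)$.
Say a vertex is {\em strong in} $U\subseteq V(G)$ if it is $(p,h,m)$-rich in $U\setminus S$ whenever $0\le h\le s$ and $|S|\le B_p-h\sigma$.
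This is preserved by enlarging $U$; and since $B_p\ge s\sigma$, it implies being $(p,s,m)$-rich in $U$.
Say $U$ {\em grows from} $A\subseteq U$ if $U\setminus A$ can be ordered as $u_1\LL u_n$ so that each $u_i$ is strong in $A\cup\{u_1\LL u_{i-1}\}$.

\step{1}{Let $U$ grow from $A$, let $1\le h\le s$, and let $|S|\le B_p-h\sigma$. If $x$ has at least $(p+1)d$ neighbours in $U\setminus S$, and fewer than $pd$ in $A\setminus S$,
then $x$ is $(p+1,h,m)$-rich in $U\setminus S$.}
Let $u_i$ be one of the first $d$ neighbours of $x$ in $U\setminus(A\cup S)$. Let $U'=A\cup\{u_1\LL u_{i-1}\}$ and $S'=S\cup(N[x]\cap U')$.
Then $|S'|\le|S|+(p+1)d\le B_p-(h-1)\sigma$. So $u_i$ is $(p,h-1,m)$-rich in $U'\setminus S'$, which is a subset of $(U\setminus S)\setminus N[x]$. This proves (1).

\step{2}{Let $(A,Z)$ be $(p,m)$-good, and let $U$ grow from $A$. If $x$ is not dense to $Z$ and has at least $B$ neighbours in $U$, then $x$ is strong in $U$.}
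Let $1\le h\le s$ and $|S|\le B_p-h\sigma$. Then $x$ has at least $\sigma\ge(p+1)d$ neighbours in $U\setminus S$. If at least $pd$ of them are in $A$ we use that $(A,Z)$ is good,
and otherwise we use (1). Either way $x$ is $(p,h,m)$-rich in $U\setminus S$. This proves (2).

\medskip

Say $C\subseteq Y$ is {\em $j$-sealed} if every vertex in $C$ has at most $jq_0$ neighbours in $Y\setminus C$ that are strong in $C$.
The intersection of a $j$-sealed set and a $1$-sealed set is $(j+1)$-sealed.

\step{3}{For every $I\subseteq Y$ with $\chi(I)\ge2\Lambda^{2a}m$, there exist $v\in I$ and a $1$-sealed set $C$ with $\chi(C\cap I)\ge\Lambda^am$ and $\chi(C\setminus N(v))\le Km$.}
Let $m'=2\Lambda^am$. By hypothesis $I$ includes a $(p,m')$-good pair $(A,Z)$. Let $U$ be a maximal subset of $Y$ that grows from $A$; so no vertex of $Y\setminus U$ is strong in $U$.
The pair $(U,Z)$ is not $(p+1,m)$-good. Hence there exist $S$ with $|S|\le B_{p+1}=B_p-s\sigma$, and a vertex $x_0$, not dense to $Z$ and with at least $(p+1)d$ neighbours in $U_0=U\setminus S$,
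such that $x_0$ is not $(p+1,s,m)$-rich in $U_0$. By (1), $x_0$ has at least $pd$ neighbours in $A\setminus S$, and so it is $(p,s,m')$-rich in $A\cap U_0$.

We will choose $x_1\LL x_{p-1}\in A$ such that, writing $U_{i+1}=U_i\setminus N[x_i]$, for $0\le i\le p-1$:
\begin{center}
$x_i$ is $(p-i,s-i,m')$-rich in $A\cap U_i$, and is not $(p+1-i,s-i,m)$-rich in $U_i$.
\end{center}
Given $x_i$, let $X_i$ be the set of its neighbours in $U_i$ that are $(p-i,s-i-1,m)$-rich in $U_{i+1}$. Then $|X_i|<d$.
If $i\le p-2$, then $x_i$ has $d$ neighbours in $A\cap U_i$ that are $(p-i-1,s-i-1,m')$-rich in $A\cap U_{i+1}$, and we let $x_{i+1}$ be one that is not in $X_i$.

Let $v=x_{p-1}$; since $p\ge2$, we have $v\in A\subseteq I$. Now $v$ is $(1,s-p+1,m')$-rich in $A\cap U_{p-1}$. As $|X_{p-1}|<d$, this can only be because
$\chi(N(v)\cap A\cap U_{p-1})\ge m'$. Let $R=(N(v)\cap U_{p-1})\setminus X_{p-1}$. No vertex in $R$ is $(1,s-p,m)$-rich in $U_p$. By \ref{creature} there exists $X\subseteq U_p$
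with $\chi(X)\le Km$, such that every vertex in $C=R\cup X$ has at most $sd$ neighbours in $U_p\setminus X$. We have $\chi(C\cap I)\ge m'-d\ge\Lambda^am$, and $C\setminus N(v)=X$.

It remains to show that $C$ is $1$-sealed. Let $e\in Y\setminus C$ be strong in $C$. Then $e\in U$, since $C\subseteq U$.
Suppose that $e\in N(x_i)\cap U_i$, where $0\le i\le p-1$. Then $e\in X_i$: for $i=p-1$ this is because $e\notin R$, and for $i<p-1$ it is because $e$ is $(p,s,m)$-rich in $C\subseteq U_{i+1}$.
So $e$ belongs either to $U_p\setminus X$ or to
$$S\cup\{x_0\LL x_{p-1}\}\cup X_0\cup\cdots\cup X_{p-1},$$
a set of size at most $B+sd$. Since $q_0=B+2sd$, this proves (3).

\medskip

Say $C\subseteq Y$ has {\em level} $j$ if it is $j$-sealed, and there is a clique $Q$ of size $j$ with $\chi(C\setminus N(v))\le Km$ for each $v\in Q$. (A set may have several levels.)
Say $Y'\subseteq Y$ is {\em $j$-clear} if $\chi(C\cap Y')<\Lambda^am$ for every set $C$ of level $j$. Let $\mu=3\Lambda^{2a}m$.

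\step{4}{Let $0\le j\le w$. If $Y'$ is $(j+1)$-clear, then $\chi(C\cap Y')\le\mu$ for every set $C$ of level $j$.}
Suppose not, and let $Q$ be the corresponding clique. The set $I$ of vertices in $C\cap Y'$ adjacent to every vertex in $Q$ satisfies $\chi(I)\ge\mu-wKm\ge2\Lambda^{2a}m$.
Let $v\in I$ and $C'$ be given by (3). Then $C\cap C'$ has level $j+1$, with the clique $Q\cup\{v\}$, and $\chi(C\cap C'\cap Y')\ge\Lambda^am$, a contradiction. This proves (4).

\step{5}{Let $0\le j\le w$. Every $(j+1)$-clear set $Y'$ has a $j$-clear subset $Y''$ with $\chi(Y'\setminus Y'')\le 12Kk\,g_s(k)\mu$.}
We choose sets $Z_i,W_i,C_i\subseteq Y'$ for $i=1,2,\ldots$, as follows. If $Y''=Y'\setminus(W_1\cup\cdots\cup W_{i-1})$ is $j$-clear, stop.
Otherwise there is a set $C$ of level $j$ such that $C\cap Y''$ includes a $(p,m)$-good pair $(A,Z_i)$. Let $C_i$ be a maximal subset of $C\cap Y'$ that grows from $A$.
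By (4), $\chi(C_i)\le\mu$. Let $F$ be the set of vertices in $Y'\setminus C_i$ with fewer than $B$ neighbours in $C_i$, and let $W_i$ be the set of vertices in $C_i$ with fewer than $d$ neighbours in $F$.
By \ref{pendant}, $\chi(C_i\setminus W_i)\le m_0\le m$. In particular $W_i$ meets $Z_i$, and so the process terminates.

Let $e\in Y'\setminus(C_i\cup F)$, not dense to $Z_i$. By (2), $e$ is strong in $C_i$, and hence in $C$; and $e\notin C$, by the maximality of $C_i$.
Since $C$ is $j$-sealed, it follows that every vertex in $W_i$ has at most $jq_0+d\le q$ neighbours in $Y'\setminus C_i$ that are not dense to $Z_i$.
Thus the hypotheses of \ref{blocks} hold in $G[Y']$. This proves (5).

\medskip

No set has level $w+1$, so $Y$ is $(w+1)$-clear. On the other hand $Y$ has level $0$, so every $0$-clear set has chromatic number less than $\Lambda^am$.
By $w+1$ applications of (5), and since $k\le w\le q$,
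$$\chi(Y)<\Lambda^am+36(w+1)Kk\,g_s(k)\Lambda^{2a}m\le\Lambda^{2a+1}m.$$
This proves \ref{induction}.~\bbox

\noindent{\bf Proof of \ref{recurrence}.\ \ }
Suppose that there is an $(s+1,m_0)$-good pair $(A,Z)$. Let $Z'$ be the set of vertices in $Z$ with at least $\sigma=(s+1)d$ neighbours in $Z$.
Then $\chi(Z\setminus Z')\le\sigma\le\chi(Z)/\Lambda$. Every vertex in $Z'$ is dense to $Z$, since otherwise it would be $(s+1,s,m_0)$-rich in $A$, and so $s$-tall.
Since $\Lambda>w+1$, every set of at most $w$ vertices in $Z'$ has a common neighbour in $Z'$. But then $\omega(G)>w$, a contradiction.

So there is no such pair. By \ref{base} and \ref{induction}, $\chi(G)<\Lambda^am_0$, where $a$ depends only on $s$ and $d$.
The result follows from the definitions of $\Lambda$ and $m_0$. This proves \ref{recurrence}.~\bbox

We deduce \ref{reduction}, restated here:
\begin{thm}\label{reduction2}
For every rooted tree $(T,r)$ of height $s\ge 1$ there exists $c$ such that for all $w\ge1$, every graph $G$ with no path-induced
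copy of $(T,r)$ and with $\omega(G)\le w$ satisfies $\chi(G)\le (2w\,g_s(w))^c$.
\end{thm}
\Proof
Let $d=|V(T)|$; then $\chi(G)\le f_s(w)$. By \ref{recurrence} with $k=w$, and since $g_h\le g_s$ for $h\le s$, there exists $c'$ such that
$f_h(w)\le(2w\,g_s(w))^{c'}(1+f_{h-1}(w))$ for $1\le h\le s$. Since $f_0(w)=0$, we may take $c=s(c'+1)$. This proves \ref{reduction2}.~\bbox

In view of this, \ref{mainthm} (which is trivial for height zero) follows from its special case for paths:
\begin{thm}\label{paths}
For every $s\ge1$ there exists $c$ such that $g_s(w)\le w^{2^{c\sqrt{\log\log w}}}$ for all $w\ge4$.
\end{thm}
\Proof
For $j\ge0$ let $w_j=2^{2^{j^2}}$, and let $a_{s,j}=\log g_s(w_j)/\log w_j$. We show first, by induction on $s$, that there exists $\alpha\ge1$, depending only on $s$,
with $a_{s,j}\le\alpha^{j+1}$ for all $j$. This is true for $s=1$, since $g_1(w_j)=1$. Let $s\ge2$, and let $b\ge1$ be a constant satisfying \ref{recurrence} with $d=1$.

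Let $j\ge1$, $w=w_j$ and $k=w_{j-1}$; thus $w=k^n$, where $n=2^{2j-1}$. For $0\le x\le w$ let $\phi(x)=\max\{g_s(x),g_s(k),g_{s-1}(w)\}$. Then
$$\phi(x)\le 3(2w\,g_s(k))^b\,\phi(\lfloor x/(k+1)\rfloor),$$
by \ref{recurrence} if $x\ge k$, and trivially if $x<k$. Applying this $n$ times, we obtain
$$g_s(w)\le 3^n(2w\,g_s(k))^{bn}\,g_s(k)\,g_{s-1}(w).$$
Taking logarithms and dividing by $\log w=n\log k$ gives
$$a_{s,j}\le (2b+2)4^j+(b+1)a_{s,j-1}+a_{s-1,j},$$
and the existence of $\alpha$ follows.

Now let $w\ge4$ be arbitrary, and choose $j\ge1$ with $w_{j-1}<w\le w_j$. Then $j\le\sqrt{\log\log w}+1$ and $\log w_j\le4^j\log w$. Hence
$$\log g_s(w)\le\alpha^{j+1}4^j\log w\le 2^{c\sqrt{\log\log w}}\log w$$
for some $c$ depending only on $s$. This proves \ref{paths}, and hence \ref{mainthm}.~\bbox

\section{Strengthenings}

The natural strengthening of \ref{mainthm} is the polynomial bound asked for in~\cite{note}, and we have not been able to prove or disprove it.
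By \ref{reduction}, it holds for a rooted tree of height $s$ if and only if it holds for $P_{s+1}$-free graphs, so the first open case is that of $P_8$.
A polynomial bound for all paths would imply the Erd\H{o}s-Hajnal conjecture for paths, which was recently proved by Huang, Zhou and Zhou~\cite{ehpaths1} and by Nguyen~\cite{ehpaths2}.

There are two losses in \ref{recurrence}. The factor $g_s(k)$ is paid every time we apply \ref{blocks}, and so appears with an exponent larger than one.
There is also a power of $w$, where one would like a power of $k$. It arises because the sets $Z_i$ must be dense enough to one another to combine cliques of total size $w$,
and because there are $w+1$ levels in the proof of \ref{induction}.

Finally, it is shown in~\cite{note} that Ramsey arguments give some control over the edges between different branches of a path-induced tree.
Those arguments start from a tree whose degrees grow with $t$. Our constants depend on the tree, so \ref{mainthm} does not automatically extend to that setting.

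\end{document}
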